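\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\z}{\mathbf z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Bogomolov--Miyaoka--Yau inequality for Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
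We prove that the total space of every Lefschetz fibration of fiber
genus at least two over a closed surface of positive genus satisfies
$c_1^2\leq3c_2$. No complex structure is assumed, and there is no
restriction on the monodromy or the fundamental group. Equality
occurs for every positive base genus. It follows that the supremum
of the slopes of Lefschetz fibrations over the sphere is nine.
The proof counts solutions of an elliptic equation for
$PU(2,1)$-connections. Its main step is an a priori bound for the
noncompact part of the connection.
\end{abstract}

\maketitle

\section{Introduction}

Akhmedov, Park, and Yeung~\cite{APY} used braids and ruled surfaces
to produce infinite families of symplectic fake quadrics, almost all
of which carry no complex structure. Symplectic four-manifolds with
given Chern numbers can therefore far outnumber complex surfaces.
Yet no known symplectic construction gets past the
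Bogomolov--Miyaoka--Yau inequality $c_1^2\leq3c_2$ of
\cite{Miyaoka,Yau}. In terms of the Euler characteristic $e$ and the
signature $\sigma$, this inequality is $3\sigma\leq e$. A central
problem of symplectic geography is whether it holds for all closed
symplectic four-manifolds other than irrational ruled surfaces and
their blow-ups; see \cite[Remark~10.2.16]{GS}, and
\cite[Section~6]{FHP} for its status in 2026. Here we solve this
problem for Lefschetz fibrations over surfaces of positive genus.

By a Lefschetz fibration we mean a smooth map $\pi:X\to\Sigma_h$ from
a closed oriented four-manifold onto a closed oriented surface of
genus $h$, with connected fibers, that has the form
$(z_1,z_2)\mapsto z_1z_2$ in oriented charts at each critical point.
If the fiber genus $g$ is at least two, then $X$ has a symplectic
form with symplectic fibers \cite[Theorem~10.2.18]{GS}. If there are
$n$ critical points, then $e(X)=4(g-1)(h-1)+n$.

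\begin{theorem}\label{thm:main}
Let $X\to\Sigma_h$ be a Lefschetz fibration with fiber genus
$g\geq2$, base genus $h\geq1$, and $n$ critical points. Then
$c_1^2(X)\leq3c_2(X)$. Equivalently,
\[
 3\sigma(X)\leq4(g-1)(h-1)+n.
\]
\end{theorem}

Note that the coefficient of $n$ does not depend on $g$. Equality
holds for the Albanese fibration of the Cartwright--Steger surface,
which has $(g,h,n)=(19,1,3)$ \cite{CKY,KY}. It also holds for
fibrations with $(g,h,n)=(4,2,3)$, and hence, by pullback, for every
$h\geq1$. Baykur, Stipsicz, and Szab\'o~\cite{BSS} recently gave
explicit monodromy factorizations of both types.

The \emph{slope} of a fibration with $n+\sigma>0$ is the ratio of
$K_\pi^2=2n+3\sigma$ to $\chi_\pi=(n+\sigma)/4$.

\begin{corollary}\label{cor:slope}
Every Lefschetz fibration $X\to S^2$ of fiber genus at least two
satisfies $3\sigma(X)\leq n$, or equivalently $K_\pi^2\leq9\chi_\pi$.
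The supremum of the slopes of these fibrations is exactly nine.
\end{corollary}

For the proof we consider a unitary connection $A$ on a rank-two
bundle $E$ and an $E$-valued one-form $\phi$. Together they form a
$PU(2,1)$-connection. We study an elliptic equation for $(A,\phi)$
with a perturbation of size $r$. If $3\sigma>e$, a Chern--Weil
identity excludes solutions for small $r$. For large $r$ a symplectic
form provides exactly one solution of moderate size. As $r$
decreases, this solution must therefore escape to infinity
(Corollary~\ref{cor:escape}). We show that it cannot do so on a
suitable fibered manifold built from a counterexample to
Theorem~\ref{thm:main}.

Integral estimates control all of $\phi$ except the part that comes
from the base (Section~\ref{sec:metric}). No such estimate can
control that part, since the base has harmonic one-forms. Nor can we
afford to kill the fundamental group of the base, since for $h\geq2$
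its rank grows as fast as $3\sigma-e$ under coverings. We use the
structure of the group instead. A large field $\phi$ singles out a
circle subgroup of $PU(2,1)$ that commutes with it. The curvature in
this direction must have a prescribed cohomology class, and we choose
the perturbation so that the equation demands a different class
(Section~\ref{sec:base}).

The earlier general bound for relatively minimal fibrations with
$h\geq1$ is $c_1^2\leq5c_2$, due to Stipsicz~\cite{StipsiczChern};
see also Li~\cite{Li}. For surface bundles, Kotschick~\cite{Kotschick}
proved $2|\sigma|\leq e$, and the case $n=0$ of
Theorem~\ref{thm:main} is a result of Hamenst\"adt~\cite{Hamenstadt}.
Over the sphere, Ozbagci's signature bound~\cite{Ozbagci} gives slope
at most ten, and Baykur and Hamada~\cite{BH} constructed slopes
greater than eight. We do not prove the inequality for all symplectic
four-manifolds. Applied to a Lefschetz pencil of genus $g\geq2$ with
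$b$ base points, Corollary~\ref{cor:slope} gives only
$c_1^2\leq3c_2+4(g-1+b)$.

Several ideas in the proof come from elsewhere. The group $PU(2,1)$
enters as in Simpson's proof of the complex
inequality~\cite{Simpson}. The unperturbed equations and their energy
identity are a real form of those of Kapustin and Witten~\cite{KW,GU}.
Taubes~\cite{TaubesSL2} analyzed the noncompactness of such equations
for $SL(2,\C)$. Feehan and Leness~\cite{FL} proposed approaching the
inequality through non-abelian monopoles, by a different argument
based on Morse theory. Proposition~\ref{prop:canonical} adapts Taubes's
large perturbation~\cite{Taubes}, and Lemma~\ref{lem:witten} uses
Witten's deformation~\cite{Witten}. Base change followed by a fixed
fiber sum appears in \cite{StipsiczBMY}.

\section{Connections with structure group $PU(2,1)$}
\label{sec:connections}

Let $M$ be a closed connected oriented Riemannian four-manifold and
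$E\to M$ a Hermitian bundle of rank two. Unmarked norms $\|\cdot\|$
are $L^2$ norms. The letters $c$ and $C$ denote positive constants
that may change from line to line.

Write $\mathfrak{pu}(2,1)=\mathfrak u(2)\oplus\C^2$, where $(a,x)$ is
the class of
$\left(\begin{smallmatrix}a&x\\x^*&0\end{smallmatrix}\right)$ modulo
scalars. Then $[a,x]=ax$, and for $x,y\in\C^2$,
\begin{equation}\label{eq:bracket}
 [x,y]=\mu+(\tr\mu)\Id,\qquad \mu=xy^*-yx^*.
\end{equation}
This vanishes only when $x$ and $y$ are linearly dependent over $\R$.
We use the positive definite inner products
\[
 \la a,a'\ra=-\tr(aa')+\tfrac13\tr a\,\tr a',\qquad
 \la x,y\ra=2\operatorname{Re}(x^*y).
\]
The trace form on trace-free representatives is $-\la\ ,\ \ra$ on
$\mathfrak u(2)$ and $+\la\ ,\ \ra$ on $\C^2$. Its invariance gives
\begin{equation}\label{eq:invariance}
 \la a,[x,y]\ra=-\la ax,y\ra.
\end{equation}
Put $\z=i\Id$. Then $|\z|^2=2/3$ and $\la a,\z\ra=-\frac i3\tr a$.
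For a unitary connection $A$ on $E$, the form $\la F_A,\z\ra$ is
therefore closed and represents $-\frac{2\pi}3c_1(E)$.

For $\phi\in\Omega^1(M;E)$, define $Q=Q(\phi)$, $P$, and $D_A\phi$ by
\[
 Q(v,w)=[\phi(v),\phi(w)],\qquad P=F_A+Q,\qquad
 D_A\phi=\bigl(\sqrt2\,(d_A\phi)^-,\,d_A^*\phi\bigr).
\]
The $PU(2,1)$-connection $A+\phi$ has curvature $P+d_A\phi$. By
\eqref{eq:invariance} and the Jacobi identity, $\la Q\wedge Q\ra=0$.
Hence $|Q^+|=|Q^-|$ at every point.

\begin{proposition}\label{prop:identities}
For every pair $(A,\phi)$,
\begin{equation}\label{eq:energy}
 8\pi^2\bigl(c_2(E)-\tfrac13c_1(E)^2\bigr)
 =\|P^-\|^2-\|P^+\|^2+\|(d_A\phi)^+\|^2-\|(d_A\phi)^-\|^2.
\end{equation}
If $\chi$ is a real function and $\psi=\chi\phi$, then
\begin{align}
 \|d_A\psi\|^2+\|d_A^*\psi\|^2
 &=\int|\nabla\psi|^2+\Ric(\psi,\psi)
   +2\chi^2\bigl(|Q|^2-\la P,Q\ra\bigr),\label{eq:bochner}\\
 \int\la D_A\phi,D_A\psi\ra
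 &=\int\la\nabla\phi,\nabla\psi\ra+\Ric(\phi,\psi)
   -4\chi\la F_A^+,Q^+\ra.\label{eq:weitzenbock}
\end{align}
\end{proposition}

\begin{proof}
The first identity is the Chern--Weil formula for the trace-free
curvature of $E\oplus\C$, computed with the connection $A+\phi$.
For a $\mathfrak u(E)$-valued two-form $a$, put
$(a\cdot\phi)_j=\sum_ia_{ij}\phi_i$ in an orthonormal frame. The
standard Weitzenb\"ock formulas on one-forms are
\[
 d_A^*d_A+d_Ad_A^*=\nabla^*\nabla+\Ric+F_A\cdot{},\qquad
 D_A^*D_A=\nabla^*\nabla+\Ric+2F_A^+\cdot{}.
\]
By \eqref{eq:invariance}, $\la a\cdot\phi,\phi\ra=-2\la a,Q\ra$.
This gives the other two identities.
\end{proof}

We next describe the direction in $\mathfrak u(E)$ that commutes with
a large field. Let $U$ be a real vector bundle with a metric and a
compatible connection. For a section $s$ of $U\otimes E$ with
components $s_j$ in an orthonormal frame of $U$, set
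\[
 \nu(s)=-\tfrac12\sum_j[s_j,is_j]
       =i\sum_j\bigl(s_js_j^*+s_j^*s_j\Id\bigr),\qquad
 m(s)=\z-\nu(s).
\]

\begin{lemma}\label{lem:centralizer}
\mbox{}
\begin{enumerate}
\item If $|s|\leq1$, then $\frac16\leq\la\z,m(s)\ra\leq\frac23$ and
$|m(s)|\leq2$.
\item If $|s|=1$, then
$|\la[x,y],m(s)\ra|\leq|[s,x]|\,|[s,y]|$ for all $x,y\in E$.
\item If $\Omega$ is a closed two-form and $s$ is Lipschitz near its
support, then
\[
 2\int\la F_A,\nu(s)\ra\wedge\Omega
 =\int\bigl(\la\nabla s\wedge i\nabla s\ra-\la F_Us,is\ra\bigr)
   \wedge\Omega.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:invariance}, $\la a,\nu(s)\ra=\frac12\la as,is\ra$.
Thus $\la\z,\nu(s)\ra=\frac12|s|^2$ and $|\nu(s)|\leq|s|^2$, which
proves (1). The same formula and Stokes's theorem for
$\la\nabla s,is\ra\wedge\Omega$ prove (3).

If $|s|=1$, then $\Pi=2\sum s_js_j^*$ is nonnegative with trace one,
and $m(s)=\frac i2(\Id-\Pi)$. Hence
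$|\la[x,y],m(s)\ra|\leq|y^*(\Id-\Pi)x|$. Moreover,
\[
 x^*(\Id-\Pi)x=2\sum_j|\det(s_j,x)|^2\leq\sum_j|[s_j,x]|^2.
\]
For the last inequality, use a unitary basis whose first vector is
proportional to $s_j$. Both off-diagonal entries of $[s_j,x]$ then
have modulus $|\det(s_j,x)|$. The Cauchy--Schwarz inequality for
$\Id-\Pi$ now gives (2).
\end{proof}

\section{Continuation of solutions}
\label{sec:continuation}

From now on $M$ is symplectic. For $k\geq0$, let $E_k$ be the bundle
with $c_1(E_k)=c_1(M)$ and $c_2(E_k)=e(M)-k$, so that $E_0\cong TM$.
On these bundles we consider the equations
\begin{equation}\label{eq:general}
 P^+=\eta\,\z+\Theta(\phi),\qquad D_A\phi=b\phi.
\end{equation}
Here $\eta$ is a real self-dual form and
$b:T^*M\otimes\C\to(\Lambda^-\oplus\Lambda^0)\otimes\C$ is a complex
linear bundle map. The term $\Theta$ is given by a smooth
$U(2)$-equivariant fiberwise map
$T^*M\otimes\C^2\to\Lambda^+\otimes\mathfrak u(2)$ with compact
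support. We require it to vanish when the image of $\phi$ lies in a
complex line. We call the metric together with $(\eta,b,\Theta)$ a
\emph{datum}.

We work with pairs of class $W^{1,p}$ for a fixed $p>4$, modulo
unitary gauge transformations. Solutions of \eqref{eq:general} are
smooth in a suitable gauge. A pair is \emph{reducible} if $\phi$
takes values in a proper parallel subbundle of $E$, possibly zero.
An irreducible pair has trivial stabilizer. Up to terms of order
zero, the gauge-fixed linearization of \eqref{eq:general} is the sum
of $d_A^+\oplus d_A^*$ on $\mathfrak u(E)$ and $D_A$. By the index
theorem, its real index on $E_k$ is
\begin{equation}\label{eq:index}
 \bigl(2(4c_2-c_1^2)-2(e+\sigma)\bigr)
 +\bigl(2(c_1^2-2c_2)-2(e-\sigma)\bigr)=-4k,
\end{equation}
where $c_i=c_i(E_k)$. A solution on $E_0$ is \emph{nondegenerate} if
this operator is invertible.

\begin{proposition}\label{prop:continuation}
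Suppose $b^+(M)\geq2$. Take a smooth path of data and a continuous
family of numbers $R_\tau>0$, for $0\leq\tau\leq1$. Consider the
solutions on all $E_k$ with $\|\phi\|\leq R_\tau$. Assume that
\begin{enumerate}
\item none of them has $\|\phi\|=R_\tau$;
\item for $\tau=1$ there is exactly one, and it is an irreducible
nondegenerate solution on $E_0$.
\end{enumerate}
Then there is a solution for $\tau=0$ on some $E_k$.
\end{proposition}

\begin{proof}
\emph{Perturbations.}
Let $G_A=(1+\nabla_A^*\nabla_A)^{-1}$, formed with one fixed metric.
Start with the sections $\phi(v)$, where $v$ is a smooth vector
field. Apply any finite sequence of the operators $G_A$ and
multiplications by smooth complex functions. This defines a
collection $\mathcal S$ of smooth gauge-equivariant maps
$(A,\phi)\mapsto s\in W^{1,p}(E)$. Put $\hat s=s/\sqrt{1+|s|^2}$.
We allow ourselves to add to the two equations finite sums of terms
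\[
 \tau(1-\tau)\,\beta_1\otimes[\hat s,\hat s'],\qquad
 \tau(1-\tau)\,\beta_2\otimes\hat s\qquad(s,s'\in\mathcal S).
\]
Here $\beta_1$ and $\beta_2$ are smooth sections of $\Lambda^+$ and
$\Lambda^-\oplus\Lambda^0$, and these bundles are identified along
the path. The added terms are uniformly bounded pointwise, and their
derivatives are compact operators into $L^p$.

Fix an irreducible pair, and let $\Pi$ be the orthogonal projection
of $L^2(E)$ onto the closed span of the sections $s\in\mathcal S$.
It commutes with multiplication by functions, so it is a measurable
bundle endomorphism. It commutes with $G_A$, and hence with
$\nabla_A^*\nabla_A$. Taking commutators with functions $f$ shows
that it commutes with each $\nabla_{\operatorname{grad}f}$. Thus
$\Pi$ is parallel, and irreducibility gives $\Pi=\Id$. Countably many
of the sections $s$ therefore span almost every fiber of $E$, and
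their brackets span almost every fiber of $\mathfrak u(E)$. For
$0<\tau<1$, it follows that the perturbations span a dense subspace
of $L^p$ at this pair.

\smallskip
\noindent\emph{Compactness.}
Consider solutions with $\|\phi\|\leq R_\tau$, for perturbations in a
bounded finite-dimensional family. They satisfy
$|D_A\phi|\leq C(1+|\phi|)$ and $-\la F_A^+,Q^+\ra\geq-C$. Taking
$\chi=(1+|\phi|^2)^j$ in \eqref{eq:weitzenbock} gives
\[
 \int(1+|\phi|^2)^j|\nabla\phi|^2
 \leq C(j+1)^2\int(1+|\phi|^2)^{j+1}\qquad(j\geq0).
\]
Moser iteration bounds $\phi$ in $L^\infty$, and hence bounds $F_A^+$
in $L^\infty$. The Chern--Weil formula for $A$ then bounds $k$ and
$\|F_A\|$.

We use Uhlenbeck's compactness and removable singularity theorems in
the following form; see \cite[Section~4.4]{DK}, \cite{Uhlenbeck}, and
\cite[Section~3]{Kronheimer}. A sequence of connections on $E_k$ with
$F^+$ bounded in $L^\infty$ has a subsequence that converges, after
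gauge transformations, weakly in $W^{1,p}_{\rm loc}$ outside a finite
set. The limit extends to a $W^{1,p}$ connection on $E_{k'}$ with
$k'\geq k$, and the finite set can be taken empty if $k'=k$.

For a sequence of solutions, the second equation makes $\phi$
converge locally uniformly outside the finite set, along a further
subsequence. Kato's inequality and the maximum principle give
$\|G_As\|_\infty\leq\|s\|_\infty$, and points are removable for
bounded solutions of $(1+\nabla_A^*\nabla_A)s'=s$. By induction, each
$s\in\mathcal S$ converges boundedly, and locally uniformly outside
the finite set, to its value at the limit. The limit of $\phi$ is
bounded, so it satisfies the second equation weakly on all of $M$.
Thus the limit is a solution on $E_{k'}$, and $\|\phi\|$ converges to
its norm. If $k'=k$, elliptic estimates give strong convergence.
A limit of reducible solutions is reducible, since the parallel
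projections converge as well.

\smallskip
\noindent\emph{Reducible solutions.}
The term $\Theta$ vanishes at a reducible solution of
\eqref{eq:general}. If $\phi=0$, then $\tr F_A^+=2i\eta$. Otherwise
$E=L_1\oplus L_2$ is a parallel splitting and $\phi$ takes values in
$L_1$. By \eqref{eq:bracket}, $Q$ is diagonal and its first entry is
twice its second. Hence $2F_{L_2}^+-F_{L_1}^+=i\eta$. In either case
the harmonic part of $\eta/\pi$ is the self-dual part of an integral
class.

Replace $\eta_\tau$ by $\eta_\tau+\tau(1-\tau)w_\tau^+$, where
$w_\tau^+$ is the self-dual harmonic part of $w\in H^2(M;\R)$. Since
$b^+\geq2$, for almost every $w$ there are no reducible solutions
with $0<\tau<1$. By compactness, (1) still holds if $w$ is small.

\smallskip
\noindent\emph{The count.}
Suppose there is no solution for $\tau=0$. By compactness, (1) and
the absence of reducible solutions persist under small perturbations.
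Let $k$ be the largest integer for which $E_k$ carries a solution
with $\|\phi\|\leq R_\tau$ for some $\tau$. These solutions form a
compact set, so finitely many perturbations span the cokernels at
all of them. If $k>0$, the parametrized problem has index $1-4k<0$
by \eqref{eq:index}. By Sard's theorem, an arbitrarily small
perturbation removes these solutions, and by compactness it creates
none for larger $k$. After finitely many steps only $E_0$ carries
solutions. One more small perturbation makes them a compact
one-manifold. Its boundary is the single point in (2), which is
impossible.
\end{proof}

\section{Large perturbations}
\label{sec:large}

We now take $\eta=r\eta_0$ with $\eta_0$ harmonic and $r$ large.
We first exclude solutions whose norm is comparable to $r$.

\begin{proposition}\label{prop:strip}
Let the metric, the map $b$, and a nonzero self-dual harmonic form
$\eta_0$ vary in a compact family. Fix $0<K_0<K$ and a pointwise
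bound for $\Theta$. For all sufficiently large $r$, no solution of
\eqref{eq:general} with $\eta=r\eta_0$ on any $E_k$ satisfies
$K_0r\leq\|\phi\|\leq Kr$.
\end{proposition}

\begin{proof}
For such a solution, \eqref{eq:weitzenbock} with $\chi=1$ gives
$\|\nabla\phi\|+\|Q\|\leq Cr$. By the Kato and Sobolev inequalities,
$\|\phi\|_{L^4}\leq Cr$. Since $\|\phi\|\geq K_0r$, there is $c_0>0$
such that $\{|\phi|\geq c_0r\}$ has volume at least $c_0$. A nonzero
harmonic form vanishes only on a set of measure zero. The integral
of $|\eta_0|^2$ over $\{|\phi|\geq c_0r\}$ is therefore at least some
$c'>0$, uniformly in the family.

Let $N$ be a large integer. For some $\delta=2^{-j}$ with
$N\leq j<2N$, the integral of $|\nabla\phi|^2$ over
$\{\delta r\leq|\phi|<2\delta r\}$ is at most $Cr^2/N$. Let
$\zeta=\zeta_0(|\phi|/\delta r)$, where $\zeta_0:\R\to[0,1]$ is a
fixed smooth function equal to zero below $1$ and to one above $2$.
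Put $\hat\phi=\phi/|\phi|$. Then
\[
 \z=(1-\zeta^2)\,\z+\nu(\zeta\hat\phi)+\zeta^2m(\hat\phi).
\]
We pair each term with $F_A$ and integrate against $\eta_0$. In the
following estimates, $C$ is independent of $N$ and $r$.

The first equation in \eqref{eq:general} gives
\[
 r\la F_A^+,\eta_0\z\ra=\la F_A^+,F_A^++Q^+-\Theta\ra
 \geq\la F_A^+,Q^+\ra-C.
\]
Apply \eqref{eq:weitzenbock} with $\chi=1-\zeta^2$. On the support of
$\chi$ we have $|\phi|+|D_A\phi|\leq C\delta r$. Also
$|d\chi|\,|\phi|\leq C|\nabla\phi|$, and $d\chi$ vanishes outside
$\{\delta r\leq|\phi|<2\delta r\}$. Therefore
\[
 \int(1-\zeta^2)\la F_A,\z\ra\wedge\eta_0
 \geq-Cr(\delta^2+N^{-1})-C.
\]

Since $\|\nabla(\zeta\hat\phi)\|\leq C/\delta$,
Lemma~\ref{lem:centralizer}(3) with $U=T^*M$ shows that the second
term contributes at most $C\delta^{-2}$ in absolute value.

For the third term write $F_A=P-Q$. By
Lemma~\ref{lem:centralizer}(2),
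$|\la Q,m(\hat\phi)\ra|\leq C|Q|^2/|\phi|^2$. If $2\delta\leq c_0$,
Lemma~\ref{lem:centralizer}(1) gives
\[
 \int\zeta^2\la F_A,m(\hat\phi)\ra\wedge\eta_0
 \geq\frac r6\int\zeta^2|\eta_0|^2-C\delta^{-2}
 \geq\frac{c'r}6-C\delta^{-2}.
\]

The sum of the three contributions is
$-\frac{2\pi}3c_1(M)\cdot[\eta_0]$, which is bounded. Hence
$r\bigl(c'/6-C/N\bigr)\leq C\cdot16^N$. Fixing $N$ large, we obtain
an upper bound for $r$.
\end{proof}

For smaller solutions we use the symplectic form $\omega$. Choose a
compatible almost complex structure $J$ and the associated metric.

\begin{proposition}\label{prop:canonical}
There are $K_0>0$, a map $b$, and uniformly bounded terms $\Theta_r$
with the following property. For large $r$, equations
\eqref{eq:general} with $\eta=-3r\omega$ and $\Theta=\Theta_r$ have
exactly one solution with $\|\phi\|\leq K_0r$ on all the bundles
$E_k$ together. It lies on $E_0$, is irreducible and nondegenerate,
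and has $\|\phi\|=O(\sqrt r)$.
\end{proposition}

\begin{proof}
Write $\phi=\sqrt r\,\Phi$ and $\Phi=\alpha+\beta$, where
$\alpha:TM\to E$ is complex linear and $\beta$ is antilinear. In each
fiber, let $\mathcal V$ be the set where $\alpha$ is unitary and
$\beta=0$. Let $\rho$ be the distance from $\Phi$ to $\mathcal V$,
and set $S=Q(\Phi)^++3\omega\z$.

In a unitary frame of $TM$, regard $\alpha$ and $\beta$ as matrices
with columns $\alpha_j$ and $\beta_j$. Put
\[
 H_1=\alpha\alpha^*-\beta\beta^*-\Id,\qquad
 H_2=\alpha_1\beta_2^*-\alpha_2\beta_1^*.
\]
By \eqref{eq:bracket}, the three components of $S$ in the standard
basis of $\Lambda^+$ are $\mu+(\tr\mu)\Id$, where $\mu$ is $-iH_1$,
$H_2-H_2^*$, and $i(H_2+H_2^*)$, respectively. Thus $|S|$ is
comparable to $|H_1|+|H_2|$. If $|S|$ is small, then
$\alpha\alpha^*\geq\frac12\Id$, and so $|\beta|\leq C|H_2|$.
Consequently, there is $\epsilon>0$ such that
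\begin{equation}\label{eq:gap}
 |S|\leq\epsilon\quad\Longrightarrow\quad\rho\leq C|S|.
\end{equation}

Fix a unitary connection $A_0$ on $TM$, with curvature $F_0$. Regard
$(\alpha,\beta)$ as a section of
$(\Lambda^{0,0}\oplus\Lambda^{0,2})\otimes\Hom_\C(TM,E)$. Then $D_A$
has the symbol of the Dirac operator
$D'_A=\sqrt2(\bar\partial+\bar\partial^*)$ coupled to $A$ and $A_0$.
Their difference does not involve $A$, so we may choose $b$ with
$D_A-b=D'_A$. Let $\Theta_0(\Phi)$ be the product of
$\alpha F_0^+\alpha^*$ with a cutoff function of $\rho^2$ that equals
one near $\mathcal V$ and is supported close to $\mathcal V$. Set
$\Theta_r(\phi)=\Theta_0(\Phi)$. The equations become
\[
 \xi:=F_A^++rS-\Theta_0=0,\qquad D'_A\Phi=0.
\]
They have the irreducible solution $A=A_0$, $\Phi=\Id$ on $TM$.

Since $d\omega=0$, the almost K\"ahler identities used by
Taubes~\cite{Taubes} (see also \cite{Bourbaki}) give, for any pair,
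\[
 \|D'_A\Phi\|^2=\|\nabla\Phi\|^2
 +\int\bigl(\mathcal C(\Phi)-4\la F_A^+,Q(\Phi)^+\ra\bigr)
 +O\Bigl(\int|\beta|\,(|\beta|+|\nabla\Phi|)\Bigr).
\]
Here $\nabla\Phi=(\nabla\alpha,\nabla\beta)$. The middle integrand is
the quadratic form of Clifford multiplication by the curvature of
$\Hom_\C(TM,E)$, and $\mathcal C$ is the part that comes from $F_0$.
Because $c_1(E)=c_1(M)$, the integrals of $\la F_A^+,\omega\z\ra$ and
$\la F_0^+,\omega\z\ra$ agree. The middle integral therefore equals
\[
 \int4r|S|^2-4\la\xi,S\ra+\mathcal R(\Phi),\qquad
 \mathcal R=\mathcal C-4\la\Theta_0,S\ra+12\la F_0^+,\omega\z\ra.
\]

We claim that $|\mathcal R|\leq C\rho^2$. Since $\mathcal R$ has at
most quadratic growth, it suffices to check this near $\mathcal V$.
Use the nearest point of $\mathcal V$ to identify the fibers of $E$
and $TM$. Then
\[
 \mathcal R=\bigl(\mathcal C-4\la F_0^+,Q(\Phi)^+\ra\bigr)
            +4\la F_0^+-\Theta_0,S\ra.
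\]
The first term is the quadratic form of Clifford multiplication by
$\operatorname{ad}F_0^+$. This operator is symmetric and kills
$\Phi=\Id$, so the term is $O(\rho^2)$. Both factors in the second
term are $O(\rho)$. This proves the claim. Since $|\beta|\leq\rho$,
we conclude that for every pair and every $r\geq1$,
\begin{equation}\label{eq:coercive}
 \|\nabla\Phi\|^2+r\|S\|^2
 \leq C\bigl(\|\rho\|^2+\|\xi\|^2+\|D'_A\Phi\|^2\bigr).
\end{equation}

Now take a solution and put $I=\|\rho\|^2$. Parallel transport
preserves $\mathcal V$, so $|d\rho|\leq|\nabla\Phi|$, and
\eqref{eq:coercive} gives $\|\rho\|_{L^4}^2\leq CI$. It also shows
that $\{|S|>\epsilon\}$ has volume at most $CI/r$. Using H\"older's
inequality on this set and \eqref{eq:gap} on its complement, we get
\[
 I\leq CI/r+C(I/r)^{1/2}I.
\]
If $\|\phi\|\leq K_0r$, then $I\leq2K_0^2r+C$. For small $K_0$ and
large $r$, it follows that $I=0$. Thus $\Phi$ is a parallel unitary
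isomorphism $TM\to E$, which proves uniqueness.

Finally, let $(a,\dot\Phi)$ solve the linearized equations at
$(A_0,\Id)$. For the pair $(A_0+ta,\Id+t\dot\Phi)$, both $\xi$ and
$D'_A\Phi$ are $O(t^2)$. When $r$ is large, \eqref{eq:gap} and
\eqref{eq:coercive} show that $\|\rho\|$ and $\|\nabla\Phi\|$ are
$O(t^2)$. Hence $\dot\Phi$ is a section of $\mathfrak u(TM)$ and
$a=-d_{A_0}\dot\Phi$. The pair is therefore tangent to the gauge
orbit. Since the index is zero, the solution is nondegenerate.
\end{proof}

\begin{corollary}\label{cor:escape}
Let $M$ be a closed symplectic four-manifold with $b^+\geq2$ and
$3\sigma>e$. Choose any metric, any vector field $V$, any $K>0$, and
any self-dual harmonic form $\eta_0$ with $0<\|\eta_0\|\leq1$. Then
for some $r\geq1$ there is a solution of
\begin{equation}\label{eq:drift}
 P^+=r\eta_0\z,\qquad(d_A\phi)^-=0,\qquad d_A^*\phi+\phi(V)=0
\end{equation}
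on some $E_k$ with $\|\phi\|=Kr$ and $\|P\|+\|d_A\phi\|\leq2r$.
\end{corollary}

\begin{proof}
On $E_k$ we have
$c_2-\frac13c_1^2=\frac13(e-3\sigma)-k\leq-\frac13$. By
\eqref{eq:energy}, every solution of \eqref{eq:drift} satisfies
\[
 \|P^-\|^2+\|d_A\phi\|^2+\tfrac83\pi^2\leq\|P^+\|^2\leq\tfrac23r^2.
\]
This gives the last assertion and shows that there are no solutions
for $r=1$.

Suppose that no solution with $r\geq1$ has $\|\phi\|=Kr$. Since
$b^+\geq2$, we can join the given metric, the map $b$ determined by
$V$, and $\eta_0$ to the metric, the map $b$, and the form $-3\omega$
of Proposition~\ref{prop:canonical}, keeping the form nonzero,
self-dual, and harmonic. Shrink $K_0$ so that $K_0<K$, and choose
$r_1$ large enough for Propositions~\ref{prop:strip}
and~\ref{prop:canonical}. Define a path of data in three stages.
First increase $r$ from $1$ to $r_1$ in \eqref{eq:drift}. Next follow
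the chosen deformation with $r=r_1$. Finally turn on $\Theta_{r_1}$
linearly. With $R_\tau=Kr$, both hypotheses of
Proposition~\ref{prop:continuation} hold. Hence there is a solution
for $r=1$, a contradiction.
\end{proof}

\section{Metrics adapted to the fibration}
\label{sec:metric}

Throughout this section and the next, $\pi:M\to B$ is a Lefschetz
fibration with fiber $\Sigma$ of genus at least two, and $M$ carries
a symplectic form with symplectic fibers. We make two assumptions.
\begin{enumerate}
\item[(F1)] There is a disk $D\subset B$ containing all critical
values in its interior such that $H=\pi^{-1}(D)$ is built from one
$0$-handle and some $2$-handles.
\item[(F2)] The interior of $B_0=B\setminus\Int D$ contains a
one-holed torus $B_1$ over which $\pi$ is trivial.
\end{enumerate}
Put $M_0=\pi^{-1}(B_0)$ and $Y=\partial H$. We construct a closed
two-form, a metric, and a vector field to which
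Corollary~\ref{cor:escape} will be applied.

\subsection{The two-form}

Fix a metric on $\Sigma$ and a nonzero harmonic one-form $\kappa$.
On the product of $\Sigma$ with a flat torus having coordinates
$y_1,y_2$, the form $dy_1\wedge\kappa-dy_2\wedge*\kappa$ is closed and
self-dual. Replace $dy_j$ by $dy_j-d(\chi y_j)$, where $\chi$ is a
cutoff equal to one near the origin. As the support of $\chi$ is
scaled down, the change tends to zero in $L^2$. Identify $B_1$ with
the complement of a smaller disk about the origin. After rescaling,
we obtain a closed form $\Omega$ supported in the interior of
$B_1\times\Sigma$ with
\begin{equation}\label{eq:Omega}
 \|\Omega\|=1,\qquad\|\Omega^-\|\leq1/200.
\end{equation}
This form is \emph{mixed}, meaning that each term has one base factor
and one fiber factor. Varying $\kappa$ shows that $b^+(M)\geq2$.
Over $B_1$, the class $c_1(M)$ is the Euler class of the vertical
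tangent bundle, which is pulled back from $\Sigma$. Therefore
\begin{equation}\label{eq:c1-Omega}
 c_1(M)\cdot[\Omega]=0.
\end{equation}

\subsection{The metric and the vector field}

The group $\pi_1(B_0)$ is free and has $\pi_1(B_1)$ as a free factor.
By Moser's theorem, the monodromy lifts to a homomorphism into the
area-preserving diffeomorphisms of $\Sigma$ that is trivial on
$\pi_1(B_1)$. This gives a flat connection on $M_0\to B_0$. Attach a
flat cylinder $(-\infty,0]\times S^1$ to $B_0$, with first coordinate
$x$, and extend the flat bundle over it. Choose a smooth base metric
that agrees with the flat metrics on $B_1$ and on the cylinder.
Choose fiber metrics that induce the invariant area form, equal the
fixed metric over $B_1$, and are independent of $x$ on the cylinder.
Declaring the horizontal and vertical planes orthogonal defines a
metric on the total space. It is a product on $(-\infty,0]\times Y$.

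Let $C_0$ bound the operator norm of the derivative of the fiber
metric along unit horizontal vectors. Choose a Morse function $f_B$
on $B_0$ that has no interior local minimum and equals the inward
collar coordinate $x$ near the boundary. After composing it with a
diffeomorphism supported near its critical points, we may assume that
$\Delta f_B<0$ at these points, where
$\Delta=\dv\operatorname{grad}$. Put $W=\exp(-Nf_B)\nabla f_B$. For
large $N$,
\[
 \dv W+C_0|W|
 =\exp(-Nf_B)\bigl(\Delta f_B-N|\nabla f_B|^2+C_0|\nabla f_B|\bigr)<0
\]
on $B_0$. Extend $W$ over the cylinder as $a(x)\partial_x$, with
$a'<0$ everywhere and $a'=-1$ for $x\leq-1$. Then
\begin{equation}\label{eq:divergence}
 \dv W+C_0\mathbf 1_{B_0}|W|\leq-c.
\end{equation}
We use the same letter for the horizontal lift of $W$.

By (F1), there is a Morse function $f_H$ on $H$ that attains its
maximum along the boundary and has critical points only of indices
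zero and two. Give $H$ a metric that is Euclidean in Morse charts and
is the above product metric near the boundary, with $df_H=dx$ there.
For large $\ell$, set
\[
 M_\ell=H\cup\bigl([-\ell-1,0]\times Y\bigr)\cup M_0.
\]
This is $M$ with a metric depending on $\ell$. We regard $M_0$ as
part of each set $\{x\geq x_0\}$, and $H$ as part of each set
$\{x\leq x_0\}$.

Fix a large constant $\Lambda$, independent of $\ell$. The
requirements on it appear in the next two proofs. Define
$V=\Lambda W$ on $\{x\geq-\ell\}$. On $[-\ell-1,-\ell]\times Y$,
continue $V$ as $a_\ell(x)\partial_x$, where
$-\Lambda\leq a_\ell'\leq0$ and $a_\ell$ equals a constant $2t$ near
$-\ell-1$. On $H$ put $V=2t\nabla f_H$. Note that $t$ is comparable
to $\ell$.

On $\{x\leq0\}$ we have $V=2\nabla f$ for a function $f\leq0$ that
vanishes at $x=0$. Let $L$ be the maximum of $\exp(-f)$. Since $a$
grows linearly,
\begin{equation}\label{eq:L}
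 L\geq\exp(c\ell^2),\qquad
 \exp(-f)\geq\exp(-C\ell)\,L\quad\text{on }\{x\leq1-\ell\}.
\end{equation}

\subsection{Two integral estimates}

For the rest of this section, $r\geq1$ and $(A,\phi)$ is a smooth
pair on $M_\ell$ such that
\begin{equation}\label{eq:standing}
 d_A^*\phi+\phi(V)=0,\qquad\|P\|+\|d_A\phi\|\leq2r,\qquad
 \|\phi\|=R:=\ell Lr.
\end{equation}
All constants are independent of $\ell$, $r$, the bundle, and the
pair.

\begin{lemma}\label{lem:witten}
For large $\ell$,
\[
 \|\phi\|_{L^2\{x\geq-2\}}\geq cR,\qquad
 \|\phi\|_{L^2\{x\leq1-\ell\}}\leq\exp(C\ell)\,r.
\]
\end{lemma}

\begin{proof}
For an $E$-valued one-form $\psi$ supported in $\{x<0\}$, put
\[
 \mathcal W(\psi)=\int|\nabla\psi|^2
 +\bigl(|df|^2-\Delta f\bigr)|\psi|^2+(2\Hess f+\Ric)(\psi,\psi).
\]
We claim that $\mathcal W(\psi)\geq\|\psi\|^2$. On the cylinder,
$|df|^2\geq\Lambda^2/4$ and $|\Hess f|\leq C\Lambda$, so the terms of
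order zero are at least $|\psi|^2$ if $\Lambda$ is large. On $H$,
outside fixed neighborhoods of the critical points, they are at least
$ct^2|\psi|^2$ for large $t$. In a Morse chart write
$f_H=\mathrm{const}+\frac12\sum\epsilon_jy_j^2$ with
$\epsilon_j=\pm1$. Kato's inequality and the lowest eigenvalue of the
harmonic oscillator give
\[
 \int|\nabla\psi_j|^2+t^2|y|^2|\psi_j|^2\geq4t\int|\psi_j|^2
\]
for each component of a form supported in the chart. If the critical
point has index $\iota$, it follows that
\[
 \mathcal W(\psi)\geq\sum_j2t(\iota+\epsilon_j)\|\psi_j\|^2
 \geq2t\|\psi\|^2,
\]
since $\iota\in\{0,2\}$. Now localize with fixed functions whose
squares sum to one and whose derivatives are supported in the Morse
charts. The error is at most $C\int_H|\psi|^2$, which is absorbed for
large $t$. This proves the claim.

Let $\chi$ equal one on $\{x\leq-2\}$ and zero on $\{x\geq-1\}$, and
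take $\psi=\chi\exp(-f)\phi$. By \eqref{eq:standing},
\[
 d_A\psi+df\wedge\psi=\exp(-f)\,d_A(\chi\phi),\qquad
 d_A^*\psi+\psi(\nabla f)=-\exp(-f)\,\phi(\nabla\chi).
\]
Expand the squared norms of the left sides and integrate the cross
terms by parts. By \eqref{eq:bochner}, their sum is
\[
 \mathcal W(\psi)+2\int\chi^2\exp(-2f)\bigl(|Q|^2-\la P,Q\ra\bigr).
\]
Since $|Q|^2-\la P,Q\ra\geq-|P|^2/4$, we obtain
\[
 \int_{\{x\leq-2\}}\exp(-2f)|\phi|^2
 \leq CL^2r^2+C\int_{\{x\geq-2\}}|\phi|^2.
\]
The first assertion follows because $f\leq0$ and $Lr=R/\ell$.
The right side is at most $CR^2$, so the second assertion follows
from \eqref{eq:L}.
\end{proof}

Outside $H$, write $\phi=\phi^h+\gamma$ for the horizontal and
vertical parts. Let $d_\Sigma$ be the covariant derivative along the
fibers and $d_\Sigma^*$ its fiberwise adjoint. Let $Q'$ be the mixed
part of $Q$. The next lemma bounds several quantities in terms of
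$r$, although $\phi^h$ itself has the much larger size $R$.

\begin{lemma}\label{lem:vertical}
For large $\ell$, the $L^2$ norms of $\gamma$, $d_\Sigma^*\gamma$,
$d_\Sigma\phi^h$, and $Q'$ on $\{x\geq-3\}$ are at most
$\exp(C\ell)\,r$. The $L^2$ norms of $\nabla\phi$ and $Q$ on this set
are at most $CR$.
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{eq:bochner} with a cutoff
supported in $\{x\geq-4\}$, where $V$ is bounded independently of
$\ell$.

Let $v_1,v_2$ be an orthonormal frame of the base, and write
$\phi_j=\phi(v_j)$. Let $\nabla_j$ denote horizontal differentiation,
using $A$, the flat connection on the fibration, and the
Levi-Civita connection of the base. The mixed part of $d_A\phi$ is
\[
 G_j=\nabla_j\gamma-d_\Sigma\phi_j.
\]
The volume form is locally a product, so the first equation in
\eqref{eq:standing} reads
$\sum_j\nabla_j\phi_j=d_\Sigma^*\gamma+\phi(V)$. Apply $d_\Sigma$ and
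commute derivatives. Since $V$ is a horizontal lift, this gives
\begin{equation}\label{eq:commute}
 \sum_j\nabla_jd_\Sigma\phi_j
 =d_\Sigma d_\Sigma^*\gamma+\nabla_V\gamma-G_V
  +\sum_jF_A(v_j,\cdot)\phi_j.
\end{equation}

Let $\chi(x)$ equal zero on $\{x\leq-\ell\}$ and one on
$\{x\geq1-\ell\}$. Pair \eqref{eq:commute} with $\chi^2\gamma$,
integrate the left side by parts, and substitute
$\nabla_j\gamma=d_\Sigma\phi_j+G_j$. By \eqref{eq:invariance}, the
last term of \eqref{eq:commute} paired with $\gamma$ is
$|Q'|^2-\la P,Q'\ra$. We obtain
\begin{multline*}
 \int\chi^2\bigl(|d_\Sigma\phi^h|^2+|d_\Sigma^*\gamma|^2+|Q'|^2
   +\la\nabla_V\gamma,\gamma\ra\bigr)\\
 \leq\int\chi^2\bigl(|G|\,|d_\Sigma\phi^h|+|V|\,|G|\,|\gamma|
   +|P|\,|Q'|\bigr)
 +2\int\chi\,(C_0\chi+|d\chi|)\,|d_\Sigma\phi^h|\,|\gamma|.
\end{multline*}
The term with $C_0$ comes from the variation of the fiber metric.

The fiber metric is constant along $V$ on the cylinder. Another
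integration by parts and \eqref{eq:divergence} therefore give
\[
 \int\chi^2\la\nabla_V\gamma,\gamma\ra
 \geq-\frac12\int\bigl(\dv(\chi^2V)
      +C_0\chi^2\mathbf 1_{B_0}|V|\bigr)|\gamma|^2
 \geq\frac{c\Lambda}2\int\chi^2|\gamma|^2
     -\int|d\chi|\,|V|\,|\gamma|^2.
\]
Here $c$ does not depend on $\Lambda$. We take $\Lambda$ so large
that $c\Lambda/2$ exceeds $4C_0^2+2$. Since $|V|\leq C\ell$, the
Cauchy--Schwarz inequality now yields
\[
 \int\chi^2\bigl(|d_\Sigma\phi^h|^2+|d_\Sigma^*\gamma|^2+|Q'|^2
   +|\gamma|^2\bigr)
 \leq C\ell^2\Bigl(r^2+\int_{\{x\leq1-\ell\}}|\phi|^2\Bigr).
\]
Lemma~\ref{lem:witten} completes the proof.
\end{proof}

\section{Large fields from the base}
\label{sec:base}

Lemmas~\ref{lem:witten} and~\ref{lem:vertical} show that $\phi^h$ is
large somewhere on $\{x\geq-2\}$. We need it to be large on nearly
all of the support of $\Omega$. For this we use a quantitative form
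of the similarity principle.

\begin{lemma}\label{lem:similarity}
Let $q_j$ be smooth quadratic differentials on a connected Riemann
surface with a conformal metric. Suppose that their $L^1$ norms are
bounded, and that their $L^1$ norms on some fixed compact set are
bounded away from zero. Suppose also that
\[
 |\bar\partial q_j|\leq C|q_j|+\rho_j,\qquad
 \|\rho_j\|_{L^1}\leq C\theta_j,\qquad0<\theta_j\to0.
\]
For each compact set $Z$ there are a subsequence and $\epsilon>0$
such that $Z\cap\{|q_j|\leq\theta_j^{1/4}\}$ has area
$O(\theta_j^\epsilon)$.
\end{lemma}

\begin{proof}
Cover the surface by countably many relatively compact coordinate
disks. On each disk write $\bar\partial q_j=\mu_jq_j+\rho_j'$, where
$|\mu_j|\leq C$ and $\|\rho_j'\|_{L^1}\leq C\theta_j$. The Cauchy
transform $w_j$ of $\mu_j$ is uniformly bounded. Let $k_j$ be the
Cauchy transform of $\exp(-w_j)\rho_j'$. Then
\[
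 \exp(-w_j)\,q_j=p_j+k_j,\qquad\|k_j\|_{L^1}\leq C\theta_j,
\]
with $p_j$ holomorphic and bounded in $L^1$. After passing to a
subsequence, $p_j$ converges locally uniformly on every disk.

If the limit vanishes identically on one disk, then $q_j\to0$ in
$L^1_{\rm loc}$ there. The limit then vanishes identically on every
disk that meets it. By connectedness this contradicts the lower
bound, so no limit is identically zero. By Hurwitz's theorem, on a
compact subset of a disk we have
$|p_j(z)|\geq c\prod_{l=1}^N|z-z_{j,l}|$ for some points $z_{j,l}$ and
a fixed $N\geq1$. The set where $|p_j|\leq C\theta_j^{1/4}$ therefore
has area $O(\theta_j^{1/(2N)})$. The set where
$|k_j|\geq\theta_j^{1/4}$ has area $O(\theta_j^{3/4})$. These two
estimates prove the lemma.
\end{proof}

Let $\eta_\ell$ be the orthogonal projection of $\Omega$ onto the
self-dual harmonic forms of $M_\ell$. The difference
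$\Omega-\eta_\ell$ is the sum of an anti-self-dual harmonic form and
an exact form. The self-dual and anti-self-dual parts of an exact
form have equal norms. Hence \eqref{eq:Omega} gives
\begin{equation}\label{eq:eta}
 \|\Omega-\eta_\ell\|\leq\sqrt2\,\|\Omega^-\|\leq1/100,\qquad
 99/100\leq\|\eta_\ell\|\leq1.
\end{equation}

\begin{proposition}\label{prop:barrier}
For all sufficiently large $\ell$, there is no pair on any $E_k$
that satisfies \eqref{eq:standing} and $P^+=r\eta_\ell\z$ with
$r\geq1$.
\end{proposition}

\begin{proof}
Suppose that such pairs exist for a sequence $\ell\to\infty$. We omit
the index of the sequence and work on the fixed region
$\{x\geq-3\}$. Put $\theta=L^{-1/2}$ and $u=\phi^h/R$. By
\eqref{eq:L},
\begin{equation}\label{eq:theta}
 \exp(C\ell)\,\theta^\epsilon\longrightarrow0
 \qquad\text{for all }C,\epsilon>0.
\end{equation}
In particular, $\exp(C\ell)\,r\leq\theta R$ for large $\ell$.
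Lemmas~\ref{lem:witten} and~\ref{lem:vertical} give
\begin{equation}\label{eq:u}
 \|u\|+\|\nabla u\|\leq C,\qquad
 \|u\|_{L^2\{x\geq-2\}}\geq c,\qquad
 \|d_\Sigma u\|+\|Q(u)\|\leq C\theta.
\end{equation}
The horizontal curl of $u$ is a component of $d_A\phi/R$. Its
horizontal divergence is $u(V)+d_\Sigma^*\gamma/R$. Thus both are
bounded by $C|u|$ plus a function of $L^2$ norm $O(\theta)$.

\smallskip
\noindent\emph{The set where $u$ is small.}
In conformal coordinates $y_1+iy_2$ on the base, write
$u=u_1\,dy_1+u_2\,dy_2$ and form the Hopf differential
\[
 q=|u_1|^2-|u_2|^2-2i\la u_1,u_2\ra.
\]
It is the complex bilinear square of $u_1-iu_2\in E\otimes_\R\C$.
The $\bar\partial$-derivative of this vector is a combination of the
horizontal divergence and curl of $u$. Consequently,
$|\bar\partial q|$ is bounded by $C|u|^2$ plus a function of $L^1$
norm $O(\theta)$. The bracket \eqref{eq:bracket} is nonzero on
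real-independent vectors, so by homogeneity
\[
 \bigl(|u_1|^2+|u_2|^2\bigr)^2-|q|^2
 =4\bigl(|u_1|^2|u_2|^2-\la u_1,u_2\ra^2\bigr)
 \leq C\,|[u_1,u_2]|^2.
\]
Thus $c|q|\leq|u|^2\leq C|q|+C|Q(u)|$.

Let $\tilde q$ be the average of $q$ over the fibers. The Poincar\'e
inequality on the fibers and \eqref{eq:u} give
$\|q-\tilde q\|_{L^1}\leq C\theta$. The fiber average of $|u|^2$ is
therefore at most $C|\tilde q|$ plus a function of $L^1$ norm
$O(\theta)$. Averaging commutes with $\bar\partial$, because the flat
connection preserves area. Hence $\tilde q$ satisfies the hypotheses
of Lemma~\ref{lem:similarity} on the part $\{x>-3\}$ of the base.

Put $\lambda=\theta^{1/4}$, and let $\mathcal B$ be the subset of
$B_1\times\Sigma$ where $|u|\leq\lambda$. On $\mathcal B$ we have
$|q|\leq C\theta^{1/2}$, so either $|\tilde q|\leq\theta^{1/4}$ or
$|q-\tilde q|\geq\theta^{1/4}/2$. Along a subsequence, it follows
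that for some $\epsilon>0$,
\begin{equation}\label{eq:bad}
 \operatorname{vol}\mathcal B\leq C\theta^\epsilon.
\end{equation}

\smallskip
\noindent\emph{The curvature in the commuting direction.}
On $B_1\times\Sigma$ set $s=u/\max(|u|,\lambda)$. It is a section of
$U\otimes E$ with $U=\pi^*T^*B_1$ flat, and $|s|=1$ outside
$\mathcal B$. We estimate
\[
 I=\int\la P,m(s)\ra\wedge\Omega
\]
in two ways.

First use $P=F_A+Q$. By \eqref{eq:c1-Omega},
$\int\la F_A,\z\ra\wedge\Omega=0$. Since $\Omega$ is mixed,
Lemma~\ref{lem:centralizer}(3) and \eqref{eq:u} give
\[
 \Bigl|\int\la F_A,m(s)\ra\wedge\Omega\Bigr|
 \leq C\|d_\Sigma s\|\,\|\nabla s\|
 \leq C\theta/\lambda^2=C\theta^{1/2}.
\]
Only the mixed part $Q'$ of $Q$ contributes to $I$. By
\eqref{eq:bad} and Lemma~\ref{lem:vertical}, its contribution over
$\mathcal B$ is at most $C\theta^{\epsilon/2}\exp(C\ell)\,r$. Outside
$\mathcal B$ we have $s=\phi^h/|\phi^h|$ and $|\phi^h|\geq\lambda R$.
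For unit vectors $v$ and $w$, with $v$ horizontal and $w$ vertical,
Lemma~\ref{lem:centralizer}(2) gives
\[
 |\la Q(v,w),m(s)\ra|\leq|[s,\phi(v)]|\,|[s,\phi(w)]|
 \leq C\,\frac{|Q|\,|Q'|}{\lambda^2R^2}.
\]
Since $\|Q\|\leq CR$ and $\|Q'\|\leq\theta R$, the integral of the
right side is at most $C\theta^{1/2}$. By \eqref{eq:theta} and
$r\geq1$, we conclude that $I/r\to0$.

Next use $P=P^++P^-$ and the equation for $P^+$. This gives
\[
 I=r\int\la\z,m(s)\ra\la\eta_\ell,\Omega^+\ra
   -\int\la P^-,\Omega^-\otimes m(s)\ra.
\]
By Lemma~\ref{lem:centralizer}(1), \eqref{eq:Omega}, and
\eqref{eq:eta},
\[
 \frac Ir\geq\frac16\|\eta_\ell\|^2
  -\frac23\|\eta_\ell\|\,\|\Omega-\eta_\ell\|-4\|\Omega^-\|
 >\frac18.
\]
This is a contradiction.
\end{proof}

\section{Chern numbers and slopes}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
Write $\delta=e-3\sigma$, and suppose that $\delta(X)<0$. Since
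$h\geq1$, the base has a connected covering of every degree $d$. Let
$X_d$ be the pullback of the fibration, so that
$\delta(X_d)=d\,\delta(X)$.

Let $\gamma_1,\ldots,\gamma_{2g}$ be a standard chain of curves on
$\Sigma_g$, and let $X'\to S^2$ be the Lefschetz fibration defined by
the chain relation $(t_{\gamma_1}\cdots t_{\gamma_{2g}})^{4g+2}=1$.
Let $M$ be the fiber sum of $X_d$, $X'$, and $T^2\times\Sigma_g$. The
sum formulas give
\[
 \delta(M)=d\,\delta(X)+\delta(X')+8(g-1),
\]
which is negative for large $d$.

The last summand gives (F2). To check (F1), choose a disk $D$ in the
complement of this summand that contains all critical values, and
extend the vanishing paths of $X'$ to a full system in $D$. Then $H$
is obtained from $D^2\times\Sigma_g$ by attaching a $2$-handle along
each vanishing cycle \cite[Section~8.2]{GS}. A regular neighborhood
of the chain is $\Sigma_g$ minus a disk. We may therefore give
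$\Sigma_g$ a handle decomposition with one $0$-handle and $2g$
$1$-handles such that $\gamma_j$ meets the $j$-th cocore once and
misses the others. The $2$-handles attached along one copy of the
chain cancel all the $1$-handles of $H$. This proves (F1).

Choose $\ell$ as in Proposition~\ref{prop:barrier}. Apply
Corollary~\ref{cor:escape} to the metric of $M_\ell$, the vector
field $V$, the form $\eta_\ell$, and $K=\ell L$. It gives a pair
satisfying \eqref{eq:standing} and $P^+=r\eta_\ell\z$ with $r\geq1$.
This contradicts Proposition~\ref{prop:barrier}, so $\delta(X)\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{cor:slope}}]
The fiber sum of $X$ with $T^2\times\Sigma_g$ is a fibration over the
torus with the same signature and the same number of critical points.
Theorem~\ref{thm:main} gives $3\sigma(X)\leq n$, and
$9\chi_\pi-K_\pi^2=(n-3\sigma)/4$.

For sharpness, start with a genus-$19$ fibration over the torus with
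$n=3$ and $\sigma=1$ \cite{CKY,KY,BSS}. Let $\varphi_1$ and
$\varphi_2$ be its monodromies along two standard curves that avoid
the critical values. Pull the fibration back by multiplication by
$d$ on the torus. The result has $3d^2$ critical points and signature
$d^2$. Remove the surface bundle over a one-holed torus whose
generators have monodromies $\varphi_1^d$ and $\varphi_2^d$. The
second Betti number of the removed piece is bounded independently of
$d$. What remains is a fibration over a disk with boundary monodromy
$[\varphi_1^d,\varphi_2^d]^{\pm1}$.

Every mapping class of a closed surface is a product of positive Dehn
twists. We can therefore close this fibration by one over a disk with
$O(d)$ critical points. By Novikov additivity, the resulting
fibration over $S^2$ has
\[
 n=3d^2+O(d),\qquad\sigma=d^2+O(d).
\]
Its slope $4(2n+3\sigma)/(n+\sigma)$ tends to nine.
\end{proof}

\end{document}
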